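\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[top=30mm,bottom=30mm,left=25mm,right=25mm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\Di}{Div}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\BBR}{\mathbb R}
\newcommand{\BBS}{\mathbb S}
\newcommand{\BBD}{\mathbb D}
\newcommand{\BBI}{\mathbb I}
\newcommand{\BBA}{\mathbb A}
\newcommand{\BBB}{\mathbb B}
\newcommand{\BBF}{\mathbb F}
\newcommand{\BBG}{\mathbb G}
\newcommand{\Ba}{\boldsymbol a}
\newcommand{\Bc}{\boldsymbol c}
\newcommand{\Bf}{\boldsymbol f}
\newcommand{\Bg}{\boldsymbol g}
\newcommand{\Bn}{\boldsymbol n}
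\newcommand{\Bq}{\boldsymbol q}
\newcommand{\Bu}{\boldsymbol u}
\newcommand{\Bv}{\boldsymbol v}
\newcommand{\Bw}{\boldsymbol w}
\newcommand{\Bz}{\boldsymbol z}
\newcommand{\BB}{\boldsymbol B}
\newcommand{\BN}{\boldsymbol N}
\newcommand{\BU}{\boldsymbol U}
\newcommand{\BV}{\boldsymbol V}
\newcommand{\BW}{\boldsymbol W}
\newcommand{\Bphi}{\boldsymbol\varphi}
\newcommand{\Bpsi}{\boldsymbol\psi}
\newcommand{\CC}{\mathcal C}
\newcommand{\CG}{\mathcal G}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}
\newcommand{\CT}{\mathcal T}
\newcommand{\CW}{\mathcal W}
\newcommand{\CY}{\mathcal Y}
\newcommand{\FB}{\mathfrak B}
\newcommand{\Fa}{\mathfrak a}

\begin{document}
\title[Collapse of a cavity to a round point]{Collapse of a cavity to a round point in barotropic compressible flows with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

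\begin{abstract}
We consider the free boundary problem for the compressible Navier--Stokes equations with surface tension outside a small cavity in $\BBR^N$, $N=2,3$. No symmetry is imposed, and the surrounding flow may be large. In the plane, every small nearly circular cavity shrinks to a round point in finite time, while the density stays bounded. In space, the same happens after five coefficients of the initial shape are adjusted, and the round profile is unstable, with an explicit exponent, whenever the bulk viscosity is positive.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Model}
We consider a viscous barotropic fluid which occupies the exterior $\Omega_t=\BBR^N\setminus\overline{\CC_t}$ of a bounded cavity $\CC_t$, for $N=2,3$. With $\Gamma_t:=\pa\CC_t$, its motion obeys
\begin{equation}\label{eq:CNS}
\left\{\begin{aligned}
&\pa_t\rho+\di(\rho\Bu)=0&&\text{in }\Omega_t,\\
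&\rho(\pa_t\Bu+\Bu\cdot\nabla\Bu)-\Di\big(\BBS(\Bu)-P(\rho)\BBI\big)=0&&\text{in }\Omega_t,\\
&\big(\BBS(\Bu)-(P(\rho)-p_c)\BBI\big)\Bn=\sigma H\Bn&&\text{on }\Gamma_t,\\
&V_{\Gamma_t}=\Bu\cdot\Bn&&\text{on }\Gamma_t,\\
&(\rho,\Bu,\Omega_t)|_{t=0}=(\rho_0,\Bu_0,\Omega_0),
\end{aligned}\right.
\end{equation}
and $(\rho,\Bu)$ tends to $(\rho_*,0)$ at infinity. The viscous stress is
\[
\BBS(\Bu):=\mu\BBD(\Bu)+(\nu-\mu)\di\Bu\,\BBI,\qquad \BBD(\Bu):=\nabla\Bu+\nabla\Bu^\top .
\]
The constants $\mu,\nu,\sigma,\rho_*$ are positive, the cavity pressure $p_c\in\BBR$ is constant, and the pressure law $P\in C^1(]0,\infty[)$ is arbitrary. The unit normal $\Bn$ points into the fluid, $H:=\di_{\Gamma_t}\Bn$, and $V_{\Gamma_t}$ is the normal velocity of $\Gamma_t$.

For a bounded mass of fluid with surface tension, global solutions near equilibrium were found by Solonnikov \& Tani \cite{ST} and Zaj\c{a}czkowski \cite{Zj}. In unbounded domains, the maximal $L_p$-$L_q$ regularity of the linearized problem is due to Enomoto, von Below \& Shibata \cite{EvBS} for $\sigma=0$ and to Zhang \cite{Zh} for $\sigma>0$. For $\sigma=0$, Shibata \& Zhang \cite{SZ} went on to construct small global solutions in three-dimensional exterior domains. For $\sigma>0$, Zhao \& Zou \cite{ZZ} studied the damping of a spherically symmetric bubble which is held open by the gas inside it. In \eqref{eq:CNS} nothing holds a small cavity open. One expects it to disappear, and the question is whether and how it does.

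This question goes back to Rayleigh \cite{Ra}. For a spherical cavity in an incompressible liquid it reduces to an ordinary differential equation, which Poritsky \cite{Po} and Zababakhin \cite{Za} analysed in the viscous case. If inertia is dropped, surface tension reduces the radius at the speed $\sigma/2\mu$, a law familiar from sintering \cite{MS}. Plesset \& Mitchell \cite{PM} showed that the inviscid spherical collapse is linearly unstable. In plane incompressible Stokes flow there are exact shrinking elliptical holes, see Hopper \cite{Hop} and Crowdy \cite{Cr}. The anisotropic shrinkage of ellipsoidal pores was studied by Kanchika \& Wakai \cite{KW}.

For the incompressible Navier--Stokes equations with a free surface, splash singularities were constructed in \cite{CCFGG,CS}, and by Giga \& Gu \cite{GG} with surface tension in exterior domains. There the surface touches itself with bounded curvature. For inviscid fluids we mention the radial self-similar cavity flows of Jenssen \& Tsikkou \cite{JT}, and the axisymmetric solutions of Luo \& Yang \cite{LY}, in which a tubular cavity collapses onto a circle. We know of no theorem which follows a non-symmetric cavity in a Navier--Stokes fluid until it vanishes.
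\medskip

We prove such a theorem for \eqref{eq:CNS}. The outcome is decided by the number
\begin{equation}\label{eq:omega}
\omega:=-\frac{\mu}{\nu}\quad(N=2),\qquad\qquad \omega:=\frac{3\nu-\mu}{9\nu+5\mu}\quad(N=3).
\end{equation}
If $\omega<0$, and so always in the plane, every small nearly round cavity shrinks to a round point (Theorem \ref{thm:stable}). This is a stable singularity of the kind known for the mean curvature flow \cite{GH,Hu}. In space, $\omega$ has the sign of the bulk viscosity $\nu-\mu/3$. If $\omega\ge0$, the round collapse occurs after five coefficients of the initial shape are adjusted. If $\omega>0$, a deviation in these coefficients grows like $R^{-\omega}$ as the radius $R$ decreases (Theorem \ref{thm:unstable}).

The constants in the linear theory of \cite{Zh} depend on the domain, so that theory gives no control as $R\to0$. We argue in self-similar variables instead. There the inertia and the pressure carry a factor $R$. Without them, the shape solves a nonlocal parabolic equation of first order, as in the work of G\"unther \& Prokert \cite{GP} on Stokes drops, and we compute its spectrum. The neglected terms are nevertheless singular: the inertia contains the time derivative of the velocity, and the converging flow can amplify $\nabla\rho$ by a factor $R^{-1}$. We treat the inertia as a source in an elliptic problem whose constants are independent of $R$, and we bound it by Hoff's energy estimate for the material derivative \cite{Ho}. A single application of Schauder's theorem then gives the solution up to the time of collapse.

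Section \ref{sec:main} states the results and reduces them to a statement in self-similar time. Sections \ref{sec:ball} and \ref{sec:pert} treat the model problem without inertia and pressure, outside the ball and outside a perturbed ball. Section \ref{sec:full} treats the full problem.

\subsection{Notations and functional spaces}
We write $L_q$, $H^j_q$, $W^s_q$ and $B^s_{q,p}$ for the Lebesgue, Sobolev, Slobodeckij and Besov spaces. The symbol $\|\cdot\|_q$ is the $L_q$ norm over the domain of the function. We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $N$ and $\nu/\mu$. A constant $C_M$ may also depend on the physical parameters and on the number $M$ in \eqref{hyp:data}, but never on the radius or on time.

Let $B_d$ be the ball of radius $d$ about the origin, $\Sigma:=\pa B_1$ and $D:=\BBR^N\setminus\overline{B_1}$. Let $\CY_l$ be the space of spherical harmonics of degree $l$, with the $L_2$ norm $|\cdot|$, and let $Q$ be the orthogonal projection onto $\CY_2$. Set
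\[
X_j:=W_6^{j-1/6}(\Sigma),\quad |\cdot|_j:=\|\cdot\|_{X_j}\quad(j=0,1,2,3),\qquad \FB:=B^{7/3}_{6,2}(\Sigma)=(X_2,X_3)_{1/2,2}.
\]
Then $X_j\subset C^{j-1,1/2}(\Sigma)$ for $j\geq1$, $X_1$ is an algebra contained in $W^{1/2}_2(\Sigma)$, and
\begin{equation}\label{es:product}
|fg|_2\lesssim |f|_1|g|_2+|f|_2|g|_1 .
\end{equation}
A superscript $\perp$ denotes the subspace orthogonal to $\CY_0\oplus\CY_1$. For a function $h>-1$ on $\Sigma$ we put
\[
\CC(h):=\{\tau y:\ y\in\Sigma,\ 0\le\tau<1+h(y)\},\qquad \Gamma(h):=\pa\CC(h),\qquad D(h):=\BBR^N\setminus\overline{\CC(h)} .
\]
The small constant $\delta_0=\delta_0(N,\nu/\mu)$ below is fixed in Section \ref{sec:pert}.

\begin{defi}\label{def:sol}
A strong solution of \eqref{eq:CNS} satisfies the equations almost everywhere and has the following properties on every compact subinterval $I$ of its interval of existence.
\begin{enumerate}
\item $\CC_t=\Ba(t)+R(t)\CC(h(t))$, where $\Ba,R\in H^1_2(I)$, $R>0$, $h\in H^1_2(I;X_2^\perp)\cap L_2(I;X_3)$ and $|h|_2<\delta_0$.
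\item $\rho$ and $1/\rho$ are bounded and, with spatial norms over $\Omega_t$ and $\dot\Bu:=\pa_t\Bu+\Bu\cdot\nabla\Bu$,
\[
\rho-\rho_*\in L_\infty(I;L_2\cap H^1_6),\quad \Bu\in L_\infty(I;H^1_2\cap H^1_6)\cap L_2(I;H^2_6),\quad \dot\Bu\in L_2(I;L_2\cap L_6).
\]
\end{enumerate}
\end{defi}
The orthogonality condition on $h$ serves only to fix the centre $\Ba$ and the radius $R$.

\section{Main results}\label{sec:main}
\subsection{Stable collapse}
Let $M\geq1$, and let $\rho_0,\Bf_0$ be functions on $\BBR^N$ with
\begin{equation}\label{hyp:data}
M^{-1}\le\rho_0\le M,\qquad \|\rho_0-\rho_*\|_2+\|\nabla\rho_0\|_6+\|\Bf_0\|_2\le M .
\end{equation}
Given $R_0>0$ and a small $h_0\in\FB^\perp$, we take $\Omega_0:=R_0D(h_0)$. The initial velocity $\Bu_0\in H^1_2(\Omega_0)^N$ is the weak solution of
\begin{equation}\label{eq:u0}
2\mu\Bu_0-\Di\big(\BBS(\Bu_0)-P(\rho_0)\BBI\big)=\Bf_0\ \text{ in }\Omega_0,\qquad \eqref{eq:CNS}_3\ \text{ on }\Gamma_0 .
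\end{equation}
It exists and is unique by \eqref{es:coercive} below. Every velocity in $H^1_2$ which satisfies the boundary condition and has initial acceleration in $L_2$ is of this form. Thus \eqref{eq:u0} is the usual compatibility condition, written so that the shape can be varied while $(\rho_0,\Bf_0)$ stays fixed.

\begin{theo}\label{thm:stable}
Assume $\omega<0$, that is, $N=2$, or $N=3$ and $3\nu<\mu$. There are $\delta,\beta,C>0$ depending only on $N$ and $\nu/\mu$, and for each $M$ there is $R_*>0$ depending also on the physical parameters, with the following property. Assume \eqref{hyp:data}, $R_0\le R_*$ and $\|h_0\|_{\FB}\le\delta$, and set $\ep:=\|h_0\|_\FB+R_0^{1/12}$. Then \eqref{eq:CNS} has a unique strong solution on an interval $[0,T[$ with $|\sigma T/(2\mu R_0)-1|\le C\ep$, and the following assertions hold.
\begin{enumerate}
\item The cavity shrinks to a round point: $\Ba(t)$ converges as $t\to T$, and
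\[
\Big|\frac{2\mu R(t)}{\sigma(T-t)}-1\Big|+\|h(t)\|_{\FB}\le C\ep\Big(1-\frac tT\Big)^\beta .
\]
\item The rescaled velocity tends to a sink flow: for almost every $t$,
\[
\Big\|\nabla_y\Big(\frac{2\mu}{\sigma}\Bu\big(\Ba(t)+R(t)y,t\big)+\frac{y}{|y|^N}\Big)\Big\|_{L_6(D(h(t)))}\le C\ep\Big(1-\frac tT\Big)^\beta .
\]
\item $\frac12\inf\rho_0\le\rho\le2\sup\rho_0$ and $\int_0^T\|\dot\Bu\|_2\,dt<\infty$.
\end{enumerate}
\end{theo}

\subsection{Collapse in codimension five and instability}
For $N=3$ the space $\CY_2$ has dimension five.

\begin{theo}\label{thm:unstable}
Let $N=3$ and $3\nu\ge\mu$. There are $\delta,\beta,C,K>0$ and a Lipschitz map
\[
Z:\{\eta\in\FB^\perp:\ Q\eta=0,\ \|\eta\|_\FB\le\delta\}\to\CY_2,\qquad |Z(\eta)|\le C\|\eta\|_\FB^2,
\]
all depending only on $\nu/\mu$, and for each $M$ there is $R_*>0$, with the following property. Assume \eqref{hyp:data} and $R_0\le R_*$, fix $\eta$, and consider the initial shapes $h_0=\eta+Z(\eta)+\xi$ with $\xi\in\CY_2$.
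\begin{enumerate}
\item For some $\xi$ with $|\xi|\le CR_0^{1/12}$, all conclusions of Theorem \ref{thm:stable} hold. If $(\rho_0,\Bf_0,\eta)$ is invariant under the rotations of a regular tetrahedron centred at the origin, they hold for $h_0=\eta$.
\item If $3\nu>\mu$ and $KR_0^{1/12}\le|\xi|\le\delta$, there is a unique strong solution on an interval $[0,t_1]$, on which
\[
\Big|Qh(t)-\Big(\frac{R_0}{R(t)}\Big)^{\omega}\xi\Big|\le\frac12\Big(\frac{R_0}{R(t)}\Big)^{\omega}|\xi|+C\|\eta\|_\FB^2 .
\]
Moreover, $|Qh(t_1)|\ge\delta/2$ and $C^{-1}\le (\delta/|\xi|)^{1/\omega}R(t_1)/R_0\le C$.
\end{enumerate}
\end{theo}

\begin{rema}
\begin{enumerate}
\item The number $M$ is arbitrary, and $\delta$ does not depend on it. The restriction on $R_0$ cannot be dropped: if $p_c>P(\rho_*)$, the ball of radius $(N-1)\sigma/(p_c-P(\rho_*))$ is an equilibrium.
\item By Theorem \ref{thm:stable}(3), the velocity converges in $L_2$ in Lagrangian coordinates as $t\to T$. Hence no mass or kinetic energy concentrates at the singular point, unlike in the inviscid collapse of \cite{LY}, where kinetic energy concentrates.
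\item For $N=2$ we have $\omega\to0$ as $\nu/\mu\to\infty$, in agreement with the shrinking ellipses of \cite{Hop}. So it is the compressibility which rounds a plane cavity. For $N=3$ the range $3\nu<\mu$ is allowed in \cite{Zh}, but thermodynamics requires $3\nu\ge\mu$.
\item We do not prove that $\xi$ in Theorem \ref{thm:unstable}(1) is unique. We also leave open the stability for $3\nu=\mu$, and the behaviour after the time $t_1$.
\end{enumerate}
\end{rema}

\subsection{Reduced problem}
Let $c_0:=\sigma/2\mu$, and replace $(t,\Bu,\rho,P,p_c,\Bf_0)$ by $(c_0t,\Bu/c_0,c_0^2\rho/\sigma,P/\sigma,p_c/\sigma,\Bf_0/\sigma)$. After this change of units,
\[
2\mu=\sigma=1,\qquad \BBS(\Bu)=\tfrac12\BBD(\Bu)+\tfrac{k-1}2\di\Bu\,\BBI,\qquad k:=\nu/\mu .
\]
Put $\Pi:=P(\rho)-P(\rho_*)$ and $\varpi:=P(\rho_*)-p_c$. The weak form of $\eqref{eq:CNS}_{2,3}$ is
\begin{equation}\label{eq:weak}
\int_{\Omega_t}\big(\rho\dot\Bu\cdot\Bphi+\BBS(\Bu):\nabla\Bphi\big)=\ell_t(\Bphi):=\int_{\Omega_t}\Pi\di\Bphi-\int_{\Gamma_t}\big(\di_{\Gamma_t}\Bphi+\varpi\,\Bn\cdot\Bphi\big).
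\end{equation}
Problem \eqref{eq:u0} means \eqref{eq:weak} at $t=0$, with $\rho\dot\Bu$ replaced by $\Bu_0-\Bf_0$. We introduce
\[
s:=\int_0^t\frac{d\tau}{R(\tau)},\qquad r=r(s):=R_0e^{-s},\qquad \theta:=\frac1{12},\qquad \Bu_*(y):=-\frac{y}{|y|^N}.
\]
Let $\CP:=0$ if $\omega<0$, and $\CP:=Q$ if $\omega\ge0$. For $\eta\in\FB^\perp$ with $\CP\eta=0$ and $\|\eta\|_\FB\le\delta$, we look for a solution on $0\le s<S$ with $h(0)=\eta+Z(\eta)+\xi$, in two cases.
\begin{enumerate}[(C1)]
\item $S=\infty$, and $\xi$ is an unknown in the range of $\CP$.
\item $\omega>0$, $\xi\in\CY_2$ is given with $KR_0^\theta\le|\xi|\le\delta$, and $S$ is the least positive integer with $|\xi|e^{\omega S}\ge\delta$. In this case the endpoint $s=S$ is included.
\end{enumerate}

\begin{theo}\label{thm:reduced}
There are $\delta,K>0$, $\beta\in]0,\theta[$ and a Lipschitz map $Z$ into the range of $\CP$ with $|Z(\eta)|\lesssim\|\eta\|^2_\FB$, depending only on $N$ and $k$, such that the following holds. Under \eqref{hyp:data} and for $R_0\le R_*(M)$, there is a strong solution in each of the two cases, and
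\begin{align}
&|\xi|\lesssim R_0^\theta,\qquad\|h\|_\FB\lesssim(\|\eta\|_\FB+R_0^\theta)e^{-\beta s}&&\text{in case \rm(C1)},\label{es:C1}\\
&|Qh-e^{\omega s}\xi|\le\tfrac14e^{\omega s}|\xi|+C\|\eta\|_\FB^2&&\text{in case \rm(C2)}.\label{es:C2}
\end{align}
In both cases $\frac12\inf\rho_0\le\rho\le2\sup\rho_0$ and
\begin{gather}
|\log(R/r)|\lesssim\delta,\qquad \Big|\frac{dR}{dt}+1\Big|+\big\|\nabla_y\big(\Bu(\Ba+Ry,t)-\Bu_*(y)\big)\big\|_6\lesssim|h|_2+r^\theta,\label{es:R}\\
\Big|\frac{d\Ba}{dt}\Big|+\|\dot\Bu\|_2\le C_Mr^{-2/3}.\label{es:a}
\end{gather}
For data with tetrahedral symmetry, the solution in case {\rm(C1)} can be chosen with $h(0)=\eta$.
\end{theo}

\begin{prop}\label{prop:unique}
Two strong solutions with the same initial data have the same $\Omega_t$, $\rho$ and $\Bu$ on their common interval of existence.
\end{prop}

Both statements are proved in Section \ref{sec:full}. We first deduce the main results from them.

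\begin{proof}[The proof of Theorems \ref{thm:stable} and \ref{thm:unstable}]
Uniqueness is Proposition \ref{prop:unique}. In case (C1), \eqref{es:R} shows that $T:=\int_0^\infty R\,ds$ is finite and that $R\to0$ as $t\to T$. By \eqref{es:C1} and \eqref{es:R} we have $|dR/dt+1|\lesssim\ep e^{-\beta s}$. Integration over $[t,T[$ gives
\[
|R(t)/(T-t)-1|\lesssim\ep e^{-\beta s}.
\]
Hence $e^{-s}$, $R/R_0$ and $1-t/T$ are comparable, and $r^{-2/3}$ is integrable in $t$. Theorem \ref{thm:stable} and Theorem \ref{thm:unstable}(1) now follow from \eqref{es:C1}, \eqref{es:R} and \eqref{es:a}.

In case (C2), let $t_1$ correspond to $s=S$. We have $(R_0/R)^\omega=e^{\omega s}(1+O(\delta))$ and $\delta\le|\xi|e^{\omega S}\le e^\omega\delta$. So \eqref{es:C2} gives Theorem \ref{thm:unstable}(2) for small $\delta$.
\end{proof}

\section{Model problem outside the ball}\label{sec:ball}
\subsection{Some preliminary results}
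Fields on $D$ with gradient in $L_2$ are normalized by $\int_\Sigma\Bv=0$. Modulo constants, $C_0^\infty(\overline D)^N$ is dense among them. For $j=0,1$, let $E_j$ be the space of such fields with finite norm
\[
\|\Bv\|_{E_j}:=\|\nabla\Bv\|_{L_2(D)}+\|\nabla\Bv\|_{H^j_6(D)} .
\]

\begin{lemm}\label{lemma:ball}
Let $k>0$ and $j\in\{0,1\}$.
\begin{enumerate}
\item $\|\nabla\Bphi\|_2^2\lesssim\int_D\BBS(\Bphi):\nabla\Bphi$ whenever $\nabla\Bphi\in L_2(D)$.
\item Let $\BBF\in H^j_6(D)$ vanish outside $B_2$, and let $\Bg\in X_j^N$ have mean zero. Then there is a unique $\Bv$ with $\nabla\Bv\in L_2$ such that
\[
\int_D\BBS(\Bv):\nabla\Bphi=\int_D\BBF:\nabla\Bphi+\langle\Bg,\Bphi\rangle_\Sigma\qquad\text{for all }\Bphi\in C_0^\infty(\overline D)^N,
\]
and $\|\Bv\|_{E_j}\lesssim\|\BBF\|_{H^j_6}+|\Bg|_j$.
\end{enumerate}
\end{lemm}
\begin{proof}
(1) Let $\Bphi\in C_0^\infty(\overline D)^N$, and denote the integral by $q_k$. It is affine and nondecreasing in $k$, and $q_1=\frac14\|\BBD(\Bphi)\|_2^2$. Subtract a rigid motion from $\Bphi$, apply Korn's inequality in $D\cap B_2$, extend to $B_1$, and add the rigid motion back. This extends $\Bphi$ to $\BBR^N$ with a comparable $L_2$ norm of $\BBD(\Bphi)$. Korn's inequality in $\BBR^N$ then gives $\|\nabla\Bphi\|_2^2\lesssim q_1$.

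It remains to show $q_0\ge0$, for then $q_k\ge\min\{k,1\}q_1$. This time extend $\Bphi$ to $B_1$ by $\Bphi(y/|y|^2)$, so that $\int_{B_1}|\nabla\Bphi|^2=\int_D|y|^{4-2N}|\nabla\Bphi|^2$. The function $\nabla\Bphi:\nabla\Bphi^\top-(\di\Bphi)^2$ has integral zero over $\BBR^N$. Therefore
\[
2q_0=\int_D|\nabla\Bphi|^2-\int_{B_1}\big(\nabla\Bphi:\nabla\Bphi^\top-(\di\Bphi)^2\big)\ge\int_D|\nabla\Bphi|^2-\int_{B_1}|\nabla\Bphi|^2\ge0 .
\]

(2) Since $X_0\subset W_2^{-1/2}(\Sigma)$, the Lax--Milgram theorem gives $\Bv$ and the bound for $\|\nabla\Bv\|_2$. The natural boundary condition of a coercive form is complementing. So the classical local estimates for elliptic systems in smooth domains (\cite{ADN}, \cite[Chap.~6]{Mo}) give
\[
\|\nabla\Bv\|_{H^j_6(D\cap B_4)}\lesssim\|\BBF\|_{H^j_6}+|\Bg|_j+\|\nabla\Bv\|_2 .
\]
Outside $B_2$ we have $\Di\BBS(\Bv)=0$. Interior estimates on unit balls, summed by means of $\ell_2\subset\ell_6$, bound $\nabla\Bv$ in $H^1_6(\BBR^N\setminus B_4)$ by $C\|\nabla\Bv\|_2$.
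\end{proof}

\subsection{The solution formula}
The boundary datum in the next lemma will arise from a deformation of the sphere by $Y$.

\begin{lemm}\label{lemma:symbol}
Let $l\ge2$, $m:=l+N-2$ and $Y\in\CY_l$. The solution with $\nabla\Bv\in L_2$ of
\begin{equation}\label{eq:lin}
\Di\BBS(\Bv)=0\ \text{ in }D,\qquad \BBS(\Bv)y=\big(lm+(N-1)^2\big)Yy-N\nabla_\Sigma Y\ \text{ on }\Sigma
\end{equation}
satisfies $NY+\Bv\cdot y=\omega_lY$ on $\Sigma$, where
\begin{equation}\label{eq:omega_l}
\omega_l=\frac1{m+1}\Big(N-(l-1)^2\,\frac{m^2+lm+2l+km(m+l)}{m^2-l^2+k(m^2+l^2-2l)}\Big).
\end{equation}
Moreover $\omega_2=\omega$, $\omega_l<0$ for $l\ge3$, and $\omega_l=-(1+1/k)l+O(1)$ as $l\to\infty$.
\end{lemm}
\begin{proof}
The function $p:=|y|^{-m}Y(y/|y|)$ is harmonic. We use the classical solutions
\[
\Bv_1:=\nabla p,\qquad \Bv_2:=\big(2+k(2-l)\big)|y|^2\nabla p+2(l+m+km)\,yp .
\]
We have $\di\Bv_2=-2l(l+m-2)p$ and $\Delta\Bv_2=2kl(l+m-2)\nabla p$. So both fields are annihilated by $2\Di\BBS=\Delta+k\nabla\di$. They have gradients in $L_2(D)$ and mean zero on $\Sigma$.

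Write $(A,B)$ for $AYy+B\nabla_\Sigma Y$. Suppose a field is homogeneous of degree $-j$, with trace $(A,B)$ and divergence $dY$ on $\Sigma$. Then its traction is $\big(-jA+\frac{k-1}2d,\ \frac12(A-(j+1)B)\big)$. Thus on $\Sigma$,
\begin{align*}
\Bv_1&=(-m,\,1),&\BBS(\Bv_1)y&=\big(m(m+1),\,-(m+1)\big),\\
\Bv_2&=\big(l(2+km),\,2+k(2-l)\big),&\BBS(\Bv_2)y&=\big(-l(m-l)-kl(m^2+l-2),\ l-m+km(l-1)\big).
\end{align*}
Set $\Bv=c_1\Bv_1+c_2\Bv_2$. Add $m$ times the tangential boundary condition to the normal one, and use $lm+(N-1)^2-Nm=(l-1)^2$. This gives $c_2$, and the tangential condition then gives $c_1$:
\[
c_2=-\frac{(l-1)^2}{m^2-l^2+k(m^2+l^2-2l)},\qquad c_1=\frac{N+c_2\big(l-m+km(l-1)\big)}{m+1}.
\]
Now $\omega_l=N-mc_1+l(2+km)c_2$ is \eqref{eq:omega_l}. For $l=2$ the inner fraction in \eqref{eq:omega_l} equals $2+3/k$ if $N=2$, and $(19+15k)/(5+9k)$ if $N=3$. This yields \eqref{eq:omega}. For every $l\geq 2$ that fraction exceeds $1$, and $(l-1)^2>N$ if $l\ge3$. Finally, the fraction tends to $1+1/k$ as $l\to\infty$.
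\end{proof}

\section{Model problem outside the perturbed ball}\label{sec:pert}
\subsection{Reduction to the fixed domain}
Let $\wt h$ be the harmonic extension of $h$ to $B_1$. Let $\chi\in C_0^\infty(B_2)$ be radial and equal to $1$ near $\Sigma$. Put
\[
\Phi_h(y):=y+\chi(y)\,\wt h(y/|y|^2)\,y\qquad(y\in D).
\]
The linear map $h\mapsto\Phi_h-\mathrm{id}$ is bounded from $X_2$ to $H^2_6$, from $C^{1,1/4}$ to $C^1$, from $L_\infty$ to $L_\infty$, and from $H^j_2(\Sigma)$ to $W_2^{j+1/2}\subset H^j_3$ for $j=0,1$. If $h$ is small in $C^{1,1/4}$, then $\Phi_h$ is a diffeomorphism of $D$ onto $D(h)$. From now on $|h|_2\le\delta_0$, where $\delta_0$ will be decreased finitely many times.

Under $\Phi_h$ the form $\int_{D(h)}\BBS(\Bv):\nabla\Bphi$ becomes $\int_D\BBA_h\nabla\Bv:\nabla\Bphi$. Here $\BBA_h-\BBA_0$ vanishes outside $B_2$, and it is an analytic function of $h\in X_2$ with values in the algebra $H^1_6(D)$. By Lemma \ref{lemma:ball}(1) and scaling,
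\begin{equation}\label{es:coercive}
\|\nabla\Bphi\|_{L_2(RD(h))}^2\lesssim\int_{RD(h)}\BBS(\Bphi):\nabla\Bphi\qquad\text{for all }R>0 .
\end{equation}
For $\Bg$ of mean zero, let $\Bv=\CK(h)\Bg$ solve $\int_D\BBA_h\nabla\Bv:\nabla\Bphi=\langle\Bg,\Bphi\rangle_\Sigma$. We let $\CK(h)$ vanish on constants. Lemma \ref{lemma:ball}(2) with $\BBF=(\BBA_0-\BBA_h)\nabla\Bv$ and a Neumann series show that
\begin{equation}\label{es:K}
X_2\ni h\mapsto\CK(h)\in\CL(X_j^N;E_j)\ \text{ is bounded and analytic},\qquad j=0,1 .
\end{equation}

Define $\Bg(h)$ and $\Bv[h]$ by
\[
\langle\Bg(h),\Bphi\circ\Phi_h\rangle_\Sigma:=-\int_{\Gamma(h)}\big(\di_{\Gamma(h)}\Bphi-\BBS(\Bu_*)\Bn\cdot\Bphi\big),\qquad \Bv[h]:=\CK(h)\Bg(h).
\]
We have $\di\Bu_*=0$, $\Di\BBS(\Bu_*)=0$ and
\begin{equation}\label{eq:sink}
\BBS(\Bu_*)=\nabla\Bu_*=|y|^{-N}\big(N|y|^{-2}y\otimes y-\BBI\big).
\end{equation}
Hence $\Bg(h)$ has mean zero and $\Bg(0)=0$. The velocity of the model problem is $\Bu_h:=\Bu_*+\Bv[h]\circ\Phi_h^{-1}$. It solves
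\begin{equation}\label{eq:uh}
\int_{D(h)}\BBS(\Bu_h):\nabla\Bphi=-\int_{\Gamma(h)}\di_{\Gamma(h)}\Bphi .
\end{equation}
With smooth functions $G_i$ of $(y,h,\nabla_\Sigma h)$ we can write
\[
\Bg(h)=\di_\Sigma G_1+G_2=G_3\nabla_\Sigma^2h+G_4 .
\]
Each $G_i$ is a smooth function of $h\in X_2$ with values in $X_1$. The first expression and \eqref{es:K} show that $h\mapsto\Bv[h]$ is smooth from $X_2$ to $E_0$. The second shows that
\begin{equation}\label{eq:quasi}
\Bv[h]=\mathcal A(h)h+\Bv^\flat(h),\qquad \Bv^\flat(0)=0,
\end{equation}
with smooth maps $\mathcal A:X_2\to\CL(X_3;E_1)$ and $\Bv^\flat:X_2\to E_1$. In particular,
\begin{equation}\label{es:vh}
\|\Bv[h]\|_{E_0}\lesssim|h|_2,\qquad\|\Bv[h]\|_{E_1}\lesssim|h|_3 .
\end{equation}

\subsection{The equation for the shape}
Let $\Bw\in E_1$. This field will represent the effect of inertia and pressure. Its trace satisfies $|\Bw|_1\lesssim\|\nabla\Bw\|_6$ and $|\Bw|_2\lesssim\|\nabla\Bw\|_{H^1_6}$. On $RD(h)$ consider the velocity
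\begin{equation}\label{eq:V}
\BV(x):=\Bu_h(x/R)+\Bw\big(\Phi_h^{-1}(x/R)\big)-\Bc,\qquad\Bc\in\BBR^N .
\end{equation}
The vector $\BN:=y-\nabla_\Sigma h/(1+h)$ is normal to $\Gamma(h)$. Let $dt=R\,ds$ and $dR/dt=-b$. Then the surface $R\Gamma(h)$ has normal velocity $\BV\cdot\Bn$ exactly when
\begin{equation}\label{eq:shape}
\pa_sh=\CG(h,\Bw):=b(1+h)-(1+h)^{1-N}+(\Bv[h]+\Bw-\Bc)\cdot\BN .
\end{equation}
We determine $(b,\Bc)$ by requiring $\CG(h,\Bw)\perp\CY_0\oplus\CY_1$. This is a linear system for $(b,\Bc)$. It is invertible at $h=0$, and hence for $|h|_2\le\delta_0$. So $b$, $\Bc$ and $\CG\in X_1$ are affine functions of $\Bw|_\Sigma\in X_1^N$, with coefficients which are smooth in $h\in X_2$. Moreover $\CG(0,0)=0$ and
\begin{equation}\label{es:bc}
|b-1|+|\Bc|\lesssim|h|_2+|\Bw|_1 .
\end{equation}
For $h\in X_3^\perp$ we write $\CG(h,\Bw)=\Lambda h+\CN(h,\Bw)$, where $\Lambda:=\pa_h\CG(0,0)$.

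\begin{lemm}\label{lemma:N}
We have $\Lambda\in\CL(X_3^\perp;X_2^\perp)$ and $\Lambda Y=\omega_lY$ for $Y\in\CY_l$, $l\ge2$. Furthermore,
\begin{align*}
|\CN(h,\Bw)-\CN(h,0)|_2&\lesssim|\Bw|_2+|\Bw|_1|h|_3,\\
|\CN(h,\Bw)-\CN(h',\Bw)|_2&\lesssim(|h|_2+|h'|_2+|\Bw|_1)|h-h'|_3+(|h|_3+|h'|_3+|\Bw|_2)|h-h'|_2 .
\end{align*}
\end{lemm}
\begin{proof}
Up to terms of second order in $h$, we have on $\Gamma(h)$
\[
\Bn=y-\nabla_\Sigma h,\qquad H=(N-1)(1-h)-\Delta_\Sigma h,\qquad \BBS(\Bu_*)\Bn=(N-1)(1-Nh)y+\nabla_\Sigma h .
\]
The last formula uses \eqref{eq:sink}. As $-\Delta_\Sigma Y=lmY$, the derivative of $H\Bn-\BBS(\Bu_*)\Bn$ in the direction $Y$ is the boundary datum in \eqref{eq:lin}. So $\Bv'[0]Y$ solves \eqref{eq:lin}. The derivative of \eqref{eq:shape} at fixed $(b,\Bc)$ is therefore $NY+(\Bv'[0]Y)\cdot y=\omega_lY$. This is already orthogonal to $\CY_0\oplus\CY_1$, so the derivative of $(b,\Bc)$ vanishes.

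For the estimates, split $\BN=y+(\BN-y)$ in \eqref{eq:shape}. The terms $b(1+h)$, $(1+h)^{1-N}$ and $(\Bw-\Bc)\cdot y$ are smooth in $h\in X_2$ with values in $X_2$, and affine in $\Bw$. They obey both estimates once the linear part is removed. By \eqref{eq:quasi} the same holds for $\Bv[h]\cdot y$.

There remains the product of $\Bv[h]+\Bw-\Bc$ with $\BN-y$. Each of $f=\Bv[h]|_\Sigma$ and $f=\BN-y$ vanishes at $h=0$ and satisfies
\[
|f(h)-f(h')|_1\lesssim|h-h'|_2,\qquad |f(h)-f(h')|_2\lesssim|h-h'|_3+(|h|_3+|h'|_3)|h-h'|_2 .
\]
Thus \eqref{es:product} and \eqref{es:bc} complete the proof.
\end{proof}

Let $I_j:=[j,j+1]$, and set
\[
[h]_j:=\|h\|_{L_2(I_j;X_3)}+\|\pa_sh\|_{L_2(I_j;X_2)},\qquad \langle G\rangle_j:=\|G\|_{L_2(I_j;X_2)} .
\]
The trace theorem gives $\sup_{I_j}\|h\|_\FB\lesssim[h]_j$. By Lemma \ref{lemma:symbol} we can fix $\beta\in]0,\theta[$ such that all eigenvalues of $\Lambda$ on $\ker\CP$ are less than $-2\beta$.

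\begin{lemm}\label{lemma:MR}
For $h(0)\in\FB^\perp$ and $G\in L_{2,\rm loc}([0,\infty[;X_2^\perp)$, the equation $\pa_sh=\Lambda h+G$ has a unique solution with all $[h]_j$ finite, and
\[
[(1-\CP)h]_j\lesssim e^{-2\beta j}\|h(0)\|_\FB+\sum_{i\le j}e^{-2\beta(j-i)}\langle G\rangle_i .
\]
\end{lemm}
\begin{proof}
The Dirichlet-to-Neumann operator $\mathcal D$ of $B_1$ is elliptic of order one and equals $l$ on $\CY_l$. The semigroup $e^{-s\mathcal D}$ is symmetric and Markovian, so it is analytic on $L_6(\Sigma)$ and on $H^1_6(\Sigma)$. By the theorem of Da Prato and Grisvard, $\mathcal D$ has maximal $L_6$ regularity in $X_2=(H^1_6,H^2_6)_{5/6,6}$, with domain $X_3$. Maximal regularity on bounded intervals does not depend on the time exponent, and it survives bounded perturbations. See \cite[Chap.~3]{PS} for these facts.

By \eqref{eq:omega_l}, $\omega_l+(1+1/k)l=c+c'(l+1)^{-1}+O(l^{-2})$ for some constants $c,c'$. A multiplier of size $O(l^{-2})$ gains two derivatives in the $L_2$ scale, so it is bounded on $X_2$. Hence $\Lambda+(1+1/k)\mathcal D$ is bounded on $X_2^\perp$, and $\Lambda$ has maximal $L_2$ regularity. Its resolvent is compact, and its spectrum is $\{\omega_l\}_{l\ge2}$. The analytic semigroup $e^{s\Lambda}$ therefore decays like $e^{-2\beta s}$ on $\ker\CP$, in $X_2$, $X_3$ and $\FB$. Now split $G=\sum_i1_{I_i}G$ and add the estimates.
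\end{proof}

\subsection{Solution of the equation for the shape}
Let $\CW$ be the set of measurable maps $\Bw:[0,S[\to E_1$ such that, for almost all $s$ and all integers $0\le j<S$,
\begin{equation}\label{def:W}
\|\nabla\Bw(s)\|_2\le r(s)^{1-N/2-\theta},\qquad\|\nabla\Bw(s)\|_6\le r(s)^\theta,\qquad\|\nabla^2\Bw\|_{L_2(I_j;L_6)}\le r(j)^\theta .
\end{equation}

\begin{prop}\label{prop:shape}
There are $\delta$, $K$ and $Z$ as in Theorem \ref{thm:reduced} such that the following holds for $R_0^\theta\le\delta$. For every $\Bw\in\CW$, equation \eqref{eq:shape} has a solution with $h(0)=\eta+Z(\eta)+\xi$, which satisfies \eqref{es:C1} in case {\rm(C1)} and \eqref{es:C2} in case {\rm(C2)}. It is unique in the class \eqref{eq:ball1} or \eqref{eq:ball2}, respectively. Moreover,
\begin{equation}\label{es:kappa}
\sum_{j<S}\big([h]_j+\|\kappa\|_{L_2(I_j)}\big)\lesssim\delta,\qquad\text{where }\ \kappa(s):=|h(s)|_3+\|\nabla\Bw(s)\|_{H^1_6}.
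\end{equation}
\end{prop}
\begin{proof}
As long as $[h]_j$ and $[h']_j$ are small, Lemma \ref{lemma:N} gives
\begin{equation}\label{es:Nj}
\begin{aligned}
\langle\CN(h,\Bw)-\CN(h,0)\rangle_j&\lesssim r(j)^\theta,\\
\langle\CN(h,\Bw)-\CN(h',\Bw)\rangle_j&\lesssim\big([h]_j+[h']_j+r(j)^\theta\big)[h-h']_j .
\end{aligned}
\end{equation}

\underline{Case (C1).} We use the Lyapunov--Perron method in the class
\begin{equation}\label{eq:ball1}
(1-\CP)h(0)=\eta,\qquad \|h\|_{(\beta)}:=\sup_je^{\beta j}[h]_j\le C_0\delta .
\end{equation}
If $\CP\ne0$, then $\omega\ge0$. So in this class \eqref{eq:shape} is equivalent to
\begin{equation}\label{eq:LP}
h(s)=e^{s\Lambda}\eta+\int_0^se^{(s-\tau)\Lambda}(1-\CP)\CN(h,\Bw)\,d\tau-\int_s^\infty e^{\omega(s-\tau)}\CP\CN(h,\Bw)\,d\tau .
\end{equation}
By Lemma \ref{lemma:MR} and \eqref{es:Nj}, the right-hand side has norm at most $C(\|\eta\|_\FB+\|h\|_{(\beta)}^2+R_0^\theta)$. Its Lipschitz constant in $h$ is at most $CC_0\delta$. Fix $C_0$ large and then $\delta$ small. The contraction principle gives a unique solution, and $\|h\|_{(\beta)}\lesssim\|\eta\|_\FB+R_0^\theta$.

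Let $h^0$ be the solution for $\Bw=0$, and set $Z(\eta):=\CP h^0(0)$. Then $h^0$ is Lipschitz in $\eta$ and $\|h^0\|_{(\beta)}\lesssim\|\eta\|_\FB$. By \eqref{eq:LP}, $|\CP h^0(s)|\lesssim\|\eta\|_\FB^2$ for all $s$. By \eqref{es:Nj}, $\|h-h^0\|_{(\beta)}\lesssim R_0^\theta$. This proves \eqref{es:C1}.

\underline{Case (C2).} We seek $h=h^0+h^1$ in the class
\begin{equation}\label{eq:ball2}
h^1(0)=\xi,\qquad[h^1]_j\le C_0|\xi|e^{\omega j}\quad(j<S).
\end{equation}
The equation reads $h^1=e^{\omega s}\xi+\int_0^se^{(s-\tau)\Lambda}G\,d\tau$, with $G:=\CN(h^0+h^1,\Bw)-\CN(h^0,0)$. Since $|\xi|e^{\omega S}\lesssim\delta$, \eqref{es:Nj} gives
\[
\langle G\rangle_i\lesssim C_0\delta\big(e^{-\beta i}+e^{\omega(i-S)}\big)[h^1]_i+R_0^\theta e^{-\theta i}.
\]
The same bound without the last term holds for differences. The sum over $i<S$ of the expression in parentheses is bounded independently of $S$. Hence
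\[
\Big[\int_0^se^{(s-\tau)\Lambda}G\,d\tau\Big]_j\lesssim\sum_{i\le j}e^{\omega(j-i)}\langle G\rangle_i\lesssim\big(C_0^2\delta+K^{-1}\big)|\xi|e^{\omega j}.
\]
For small $\delta$ and large $K$ we again have a contraction, and $|Qh^1-e^{\omega s}\xi|\le\frac14e^{\omega s}|\xi|$. This proves \eqref{es:C2}.

In both cases \eqref{es:kappa} follows by summing geometric series.
\end{proof}

\section{Full problem in the moving domain}\label{sec:full}
Given $\Bw\in\CW$, we transport the density by the field \eqref{eq:V} and solve a linear momentum equation. This produces a new field $\CT\Bw$. A fixed point of $\CT$ will solve \eqref{eq:CNS} in the frame of the cavity.

\subsection{The moving domain and the density}
Fix $\Bw\in\CW$, and let $h$ be given by Proposition \ref{prop:shape}. With $b,\Bc$ from \eqref{eq:shape}, put
\[
R(s):=R_0\exp\Big(-\int_0^sb\Big),\qquad t(s):=\int_0^sR,\qquad\Omega_t:=RD(h),\qquad\CC_t:=R\,\CC(h).
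\]
By \eqref{es:bc} and \eqref{es:kappa}, $|b-1|\lesssim\kappa$ and $|\log(R/r)|\lesssim\delta$. Thus $R$ and $r$ are comparable, and for small $R_0$ we have $R,t\le1$. The domains $\Omega_t$ satisfy a cone condition with infinite cones of a fixed aperture. So the Sobolev inequalities hold in $\Omega_t$ with constants independent of $R$.

Let $\BV$ be the field \eqref{eq:V}, and set $\BV_1:=\BV-\Bu_*(\cdot/R)$ and $D_t:=\pa_t+\BV\cdot\nabla$. Scaling, \eqref{es:vh} and \eqref{def:W} give
\begin{equation}\label{es:V}
\|\nabla\BV\|_2\lesssim r^{-\theta},\qquad\|\nabla\BV\|_3\lesssim r^{-1/3},\qquad R\|\nabla\BV_1\|_\infty+R^{2-N/6}\|\nabla^2\BV_1\|_6\lesssim\kappa .
\end{equation}
In the second estimate $\Bu_h$ contributes $r^{N/3-1}$. By interpolation between $L_2$ and $L_6$, $\Bw$ contributes $(r^{-\theta}r^{N/6-1+\theta})^{1/2}$.

The field $\BV$ is $C^1$ in space, and its Lipschitz constant is locally square integrable in time. By \eqref{eq:shape}, $\Gamma_t$ has normal velocity $\BV\cdot\Bn$. So the flow $\Xi_t$ of $\BV$ is a bi-Lipschitz $C^1$ diffeomorphism of $\overline{\Omega_0}$ onto $\overline{\Omega_t}$, with second derivatives in $L_6$. The formula $\rho\circ\Xi_t=\rho_0/\det\nabla\Xi_t$ gives the unique solution of
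\begin{equation}\label{eq:rho}
D_t\rho+\rho\di\BV=0,\qquad\rho|_{t=0}=\rho_0 .
\end{equation}

\begin{lemm}\label{lemma:rho}
We have $\frac12\inf\rho_0\le\rho\le2\sup\rho_0$ and
\[
\|\rho-\rho_*\|_2+R\|\nabla\rho\|_6+\|\Pi\|_2+\|\Pi\|_\infty+R\|\nabla\Pi\|_6\le C_M .
\]
\end{lemm}
\begin{proof}
Since $\di\BV=\di\BV_1$, we have $\int\|\di\BV\|_\infty\,dt\lesssim\int\kappa\,ds\lesssim\delta$. This gives the pointwise bounds. Next,
\[
\frac d{dt}\big\|\rho^{1/2}\log(\rho/\rho_*)\big\|_2\le\|\rho^{1/2}\di\BV\|_2\le C_Mr^{-\theta},
\]
and $\int r^{-\theta}dt\lesssim1$.

The field $\Bq:=\nabla\log\rho$ satisfies $D_t\Bq=-\nabla\BV^\top\Bq-\nabla\di\BV_1$. On $\Omega_t$ we have $|x|/R\ge1-\|h\|_\infty$. So \eqref{eq:sink} and \eqref{es:V} show that $-\Bq\cdot\nabla\BV^\top\Bq\le(1+C\kappa)R^{-1}|\Bq|^2$. For $f:=\|\rho^{1/6}\Bq\|_6$ we obtain
\[
\frac{df}{ds}\le(1+C\kappa)f+C_MR^{N/6-1}\kappa .
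\]
Now $dR/ds=-bR$ and $|b-1|\lesssim\kappa$. Hence $\frac d{ds}(Rf)\le C\kappa Rf+C_M\kappa$, and \eqref{es:kappa} gives $Rf\le C_M$. The bounds for $\Pi$ follow because $P\in C^1$.
\end{proof}

\subsection{The momentum equation}
Let $\Bu_0$ solve \eqref{eq:u0} in $\Omega_0$, and let $\ell_t$ be as in \eqref{eq:weak}. We solve the linear problem
\begin{equation}\label{eq:U}
\int_{\Omega_t}\big(\rho D_t\BU\cdot\Bphi+\BBS(\BU):\nabla\Bphi\big)=\ell_t(\Bphi)\quad\text{for all }\Bphi\in H^1_2(\Omega_t)^N,\qquad\BU|_{t=0}=\Bu_0 .
\end{equation}
We identify functions on $\Omega_t$ with functions on $\Omega_0$ through $\Xi_t$. Then \eqref{eq:U} becomes
\[
(\pa_t\BU,\Bphi)+\Fa_t(\BU,\Bphi)=\ell_t(\Bphi),
\]
where $(\cdot,\cdot)$ is the scalar product of $L_2(\Omega_0,\rho_0dx)$. All norms below are still taken over $\Omega_t$, and a prime denotes the time derivative at fixed Lagrangian arguments.

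If $D_t\Bphi=0$, then $D_t\nabla\Bphi=-\nabla\Bphi\nabla\BV$. Hence
\begin{equation}\label{es:aprime}
|\Fa_t'(\Bpsi,\Bphi)|\lesssim\big\||\nabla\BV||\nabla\Bpsi|\big\|_2\|\nabla\Bphi\|_2 .
\end{equation}
We claim that also
\begin{equation}\label{es:lprime}
|\ell_t(\Bphi)|\le C_M\|\nabla\Bphi\|_2,\qquad|\ell_t'(\Bphi)|\le C_Mr^{(N-8)/6}(1+\kappa)\|\nabla\Bphi\|_2 .
\end{equation}
It suffices to take $\Bphi$ of class $C^1$. Since $D_t\Pi=-\rho P'(\rho)\di\BV$, the derivative of the volume term is at most $C_M\|\nabla\BV\|_2\|\nabla\Bphi\|_2$.

In a parametrization $X$ of $\Gamma_t$ by the flow, the capillary term is $\int g^{ij}\pa_iX\cdot\pa_j\Bphi\sqrt g$. Its derivative is the integral over $\Gamma_t$ of a bilinear expression in $\nabla_{\Gamma_t}\BV$ and $\nabla_{\Gamma_t}\Bphi$, with coefficients polynomial in $\Bn$. Pull it back to $\Sigma$ by $R\Phi_h$. It becomes $R^{N-3}\int_\Sigma\BBG:\nabla_\Sigma\Bphi$, where $|\BBG|_1\lesssim1+\kappa$. We have $X_1\subset W^{1/2}_2(\Sigma)$, and the norm of $\nabla_\Sigma\Bphi$ in $W_2^{-1/2}(\Sigma)$ is at most $CR^{1-N/2}\|\nabla\Bphi\|_2$. So this term is bounded by
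\[
CR^{N/2-2}(1+\kappa)\|\nabla\Bphi\|_2,\qquad\text{where }\ N/2-2\ge(N-8)/6 .
\]
The derivative of $\int_{\Gamma_t}\Bn\cdot\Bphi$ is bilinear in $\nabla_{\Gamma_t}\BV$ and $\Bphi$, and it vanishes for constant $\Bphi$. It therefore obeys the same bound with an extra factor $R$. The same duality bounds the surface terms of $\ell_t$ itself by $C_MR^{N/2-1}\|\nabla\Bphi\|_2$. This proves \eqref{es:lprime}. Together with \eqref{es:coercive} it gives $\|\Bu_0\|_{H^1_2}\le C_M$.

Now consider the differentiated problem
\begin{equation}\label{eq:Wdot}
(\pa_t\BW,\Bphi)+\Fa_t(\BW,\Bphi)=\ell_t'(\Bphi)-\Fa_t'(\BU,\Bphi),\qquad\BU:=\Bu_0+\int_0^t\BW,\qquad\BW(0)=\frac{\Bu_0-\Bf_0}{\rho_0}.
\end{equation}
On a compact time interval, $\Fa_t+(\cdot,\cdot)$ is uniformly bounded and coercive on $H^1_2$. The norms of $\Fa_t'$ and $\ell_t'$ are square integrable in $t$. By the theorem of J.-L. Lions \cite[Chap.~3]{LM}, an initial value in $L_2$ and a right-hand side in $L_2((H^1_2)')$ yield a unique solution in $C(L_2)\cap L_2(H^1_2)$, and it satisfies the energy identity. The term containing $\int_0^t\BW$ is absorbed by contraction on short intervals. Thus \eqref{eq:Wdot} has a solution in this class.

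The function $(\BW,\Bphi)+\Fa_t(\BU,\Bphi)-\ell_t(\Bphi)$ is constant in $t$, and it vanishes at $t=0$ by \eqref{eq:u0}. So $\BU$ solves \eqref{eq:U} and $\BW=D_t\BU$. By the energy identity, $\BU$ is the only solution with $\BU\in L_2(H^1_2)$ and $D_t\BU\in L_2(L_2)$ locally in time.

Set
\[
\Bz:=\BU-\Bu_h(\cdot/R),\qquad L(t):=1+\|\nabla\BU\|_2+\|\BW\|_2 .
\]
The following elliptic estimate, which is uniform in $R$, is proved in Subsection \ref{subsec:key}:
\begin{equation}\label{es:key}
\|\nabla\Bz\|_6\le C_ML,\qquad R\|\nabla^2\Bz\|_6\le C_M\big(L+R\|\nabla\BW\|_2\big).
\end{equation}

\begin{lemm}\label{lemma:Hoff}
We have
\[
L(t)^2+\int_0^t\|\nabla\BW\|_2^2\,dt\le C_Mr^{(N-5)/3},\qquad\|\BU\|_{H^1_2}\le C_M(1+s).
\]
\end{lemm}
\begin{proof}
By \eqref{es:key}, $\|\nabla\BU\|_6\le C_M(r^{N/6-1}+L)$. Then \eqref{es:V} gives
\[
\big\||\nabla\BV||\nabla\BU|\big\|_2\le\|\nabla\BV\|_3\|\nabla\BU\|_6\le C_MA,\qquad A:=r^{(N-8)/6}(1+\kappa)+r^{-1/3}L .
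\]
Test \eqref{eq:Wdot} with $\BW$, and use \eqref{es:coercive}, \eqref{es:aprime} and \eqref{es:lprime}. Use also $D_t\nabla\BU=\nabla\BW-\nabla\BU\nabla\BV$. We find
\begin{equation}\label{es:Hoff}
\frac d{dt}\|\rho^{1/2}\BW\|_2^2+c\|\nabla\BW\|_2^2\le C_MA^2,\qquad\frac d{dt}\|\rho^{1/2}\nabla\BU\|_2\le C_M\big(\|\nabla\BW\|_2+A\big).
\end{equation}
Recall that $L(0)\le C_M$, $t\le1$, $dt=R\,ds$ and $\|\kappa\|_{L_2(I_j)}\le1$. Integration gives
\[
L^2+\int_0^t\|\nabla\BW\|_2^2\,dt\le C_M\Big(1+\int_0^tA^2\,dt\Big)\le C_Mr^{(N-5)/3}+C_M\int_0^tr^{-2/3}L^2\,dt .
\]
Here $r^{(N-5)/3}$ increases with $t$, and $\int r^{-2/3}dt\lesssim1$. Gronwall's lemma yields the first assertion, and the same bound for $\int_0^tA^2dt$.

The interval $I_j$ has length at most $Cr(j)$ in the variable $t$. By the Cauchy--Schwarz inequality, the integral of $\|\nabla\BW\|_2+A$ over it is at most
\[
C_Mr(j)^{1/2+(N-5)/6}=C_Mr(j)^{(N-2)/6}\le C_M .
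\]
So \eqref{es:Hoff} gives $\|\nabla\BU\|_2\le C_M(1+s)$. Finally, $\|\BU\|_2\le C_M(1+\int L\,dt)\le C_M$.
\end{proof}

\subsection{Construction of the solution}
\begin{proof}[The proof of Theorem \ref{thm:reduced}]
Define $\CT\Bw:=\Bz\circ(R\Phi_h)$, normalized to have mean zero on $\Sigma$. Give $\CW$ the topology of weak convergence of $\nabla\Bw$ in $L_2(D\times I_j)$ for each $j$. Then $\CW$ is convex, compact and metrizable.

{\bf Step 1.} We show that $\CT\CW\subset\CW$. We have $\|\nabla\Bz\|_2\le\|\nabla\BU\|_2+C$. Under the dilation, the $L_q$ norm of a gradient is multiplied by $R^{1-N/q}$. Note that $1-N/6+(N-5)/6=1/6$ and $R^2ds\le dt$. So \eqref{es:key} and Lemma \ref{lemma:Hoff} give
\[
\|\nabla\CT\Bw\|_2\le C_M(1+s)r^{1-N/2},\qquad\|\nabla\CT\Bw\|_6\le C_Mr^{1/6},\qquad\|\nabla^2\CT\Bw\|_{L_2(I_j;L_6)}\le C_Mr(j)^{1/6}.
\]
Since $\theta=1/12$, these bounds imply \eqref{def:W} once $R_0\le R_*(M)$.

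{\bf Step 2.} We show that $\CT$ is continuous. Let $\Bw_n\to\Bw$ in $\CW$. We work on bounded intervals of $s$, and we may pass to subsequences. The functions $h_n$ converge weakly in $L_2(X_3)\cap H^1_2(X_2)$ and strongly in $C(X_2)$. The map $\CG$, with values in $X_1$, is affine in $\Bw$ with coefficients continuous in $h\in X_2$. So the limit solves \eqref{eq:shape} in the class \eqref{eq:ball1} or \eqref{eq:ball2}, and it equals $h$. It follows that $(b_n,\Bc_n)$ converges weakly, $R_n\to R$ uniformly, and $\Bv[h_n]\to\Bv[h]$ in $C(E_0)$.

Pull $\rho_n,\BU_n,\BW_n,\BV_n$ back to $D$ by $\Psi_n:=R_n\Phi_{h_n}$. The gradients $\nabla\Psi_n$ converge uniformly. The operator $R_nD_t$ becomes $\pa_s+\BB_n\cdot\nabla$, where
\[
\BB_n:=(\nabla\Psi_n)^{-1}(R_n\BV_n-\pa_s\Psi_n).
\]
On bounded sets, $\BB_n$ is uniformly bounded and converges weakly to the corresponding field for $\Bw$. By Lemmas \ref{lemma:rho} and \ref{lemma:Hoff}, $\rho_n$ and $\BU_n$ are bounded there in $L_\infty(H^1_2)\cap H^1_2(L_2)$. So they converge strongly in $C(L_{2,\rm loc})$, while $\nabla\BU_n$ and $\BW_n$ converge weakly. With $J_n:=\det\nabla\Psi_n$ we have
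\[
\pa_s(J_n\rho_n)+\di(J_n\rho_n\BB_n)=0,\qquad\pa_s(J_n\rho_n\BU_n)+\Di(J_n\rho_n\BU_n\otimes\BB_n)=R_nJ_n\rho_n\BW_n .
\]
In these identities, in \eqref{eq:U} and in \eqref{eq:u0}, each product has at most one factor that converges only weakly. Hence the limits solve \eqref{eq:u0}, \eqref{eq:rho} and \eqref{eq:U} for $\Bw$, in the classes where these linear problems have unique solutions. Thus $\CT\Bw_n\to\CT\Bw$.

{\bf Step 3.} By the Schauder--Tychonoff theorem, $\CT$ has a fixed point $\Bw$. For it, \eqref{eq:V} shows that $\BU-\BV$ is constant in space. Define $\Ba$ by $d\Ba/dt=\BU-\BV$ and $\Ba(0)=0$. On the translated domain $\Ba(t)+\Omega_t$, take the density $\rho(x-\Ba,t)$ and the velocity $\Bu(x,t):=\BU(x-\Ba,t)$. The translation turns $D_t$ into $\pa_t+\Bu\cdot\nabla$, and the normal velocity $\BV\cdot\Bn$ into $\Bu\cdot\Bn$. So \eqref{eq:rho} and \eqref{eq:U} become \eqref{eq:CNS}.

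The regularity required in Definition \ref{def:sol} follows from Proposition \ref{prop:shape}, Lemmas \ref{lemma:rho} and \ref{lemma:Hoff}, and \eqref{es:key}. Proposition \ref{prop:shape} gives \eqref{es:C1} and \eqref{es:C2}. The estimate \eqref{es:R} follows from \eqref{es:vh}, \eqref{es:bc} and \eqref{def:W}. Since $|\BV|\lesssim1$ on $\Gamma_t$,
\[
|d\Ba/dt|\lesssim1+\|\BU\|_{H^1_2}+\|\nabla\BU\|_6\le C_Mr^{-2/3}.
\]
With Lemma \ref{lemma:Hoff} this proves \eqref{es:a}.

Every step in the definition of $\CT$ commutes with rotations. For data with tetrahedral symmetry we may therefore take the fixed point among the equivariant elements of $\CW$, which form a closed convex set. Then $h$ is invariant. As $\CY_2$ contains no nonzero invariant function, $Qh=0$ and $h(0)=\eta$.
\end{proof}

\subsection{Proof of \eqref{es:key}}\label{subsec:key}
Fix $t$ and omit it from the notation. We subtract the rescaled \eqref{eq:uh} from \eqref{eq:U}. For $\Bphi\in C_0^\infty(\BBR^N)^N$ this gives
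\begin{equation}\label{eq:z}
\int_\Omega\BBS(\Bz):\nabla\Bphi=\int_\Omega\big(\Pi\di\Bphi-\rho\BW\cdot\Bphi\big)-\varpi\int_\CC\di\Bphi .
\end{equation}
We split $\Bz$ into a whole space part and a boundary corrector. Extend $\Pi$ into $\CC$ by reflection and a cut-off at scale $R$. By Lemma \ref{lemma:rho}, the extension satisfies
\[
\|\wt\Pi\|_2+\|\wt\Pi\|_\infty+R\|\nabla\wt\Pi\|_6\le C_M .
\]
Put $\BBF:=1_\Omega\BBS(\Bz)+1_\CC(\wt\Pi+\varpi)\BBI$, so that $\|\BBF\|_2\le C_ML$. Let $\Bz_1$, with $\nabla\Bz_1\in L_2(\BBR^N)$, solve
\[
\Di\BBS(\Bz_1)=\Di\BBF=\nabla\wt\Pi+1_\Omega\rho\BW\quad\text{in }\BBR^N .
\]
The second equality here is \eqref{eq:z}.

Split $\nabla\Bz_1$ by a smooth Fourier cut-off at frequency one. By Bernstein's inequality, the low frequency part is bounded in $L_6$ by $C\|\BBF\|_2$. For the high frequency part we use the second expression for the source. The term $\nabla\wt\Pi$ contributes at most $C\|\wt\Pi\|_6$, by Mikhlin's theorem. The term $1_\Omega\rho\BW$ contributes a function of norm at most $C\|\rho\BW\|_2$ in $H^1_2\subset L_6$. Mikhlin's theorem also bounds $\nabla^2\Bz_1$. Thus
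\begin{equation}\label{es:z1}
\|\nabla\Bz_1\|_6\le C_ML,\qquad R\|\nabla^2\Bz_1\|_6\lesssim R\|\nabla\wt\Pi\|_6+R\|\rho\BW\|_6\le C_M\big(L+R\|\nabla\BW\|_2\big).
\end{equation}

The field $\Bz_2:=\Bz-\Bz_1$ has gradient in $L_2(\Omega)$ and satisfies
\[
\int_\Omega\BBS(\Bz_2):\nabla\Bphi=\int_\CC\BBG:\nabla\Bphi,\qquad\BBG:=\BBS(\Bz_1)-(\wt\Pi+\varpi)\BBI .
\]
In $\CC$ we have $\Di\BBG=0$. So the right-hand side is the boundary functional $\BBG\Bn$, and it has mean zero. Suppose first that $R=1$. By the trace theorems for $H^1_{6/5}$ and $H^1_6$, its pull-back to $\Sigma$ has norm at most $C\|\BBG\|_{H^j_6(\CC)}$ in $X_j$, for $j=0,1$. So \eqref{es:K} applies. For general $R$ we apply this to $R^{-1}\Bz_2(R\,\cdot)$ and $\BBG(R\,\cdot)$, and obtain
\[
\|\nabla\Bz_2\|_6\lesssim\|\BBG\|_{L_6(\CC)},\qquad R\|\nabla^2\Bz_2\|_6\lesssim\|\BBG\|_{L_6(\CC)}+R\|\nabla\BBG\|_{L_6(\CC)} .
\]
Together with \eqref{es:z1}, this proves \eqref{es:key}.\qed

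\subsection{Proof of Proposition \ref{prop:unique}}
Here the constants may depend on the two solutions. It suffices to show that two solutions which agree at a time $t_0$ also agree shortly afterwards. After a translation and a dilation, we may assume that the first one has $\Ba(t_0)=0$ and $R(t_0)=1$.

For $t$ near $t_0$, both surfaces are radial graphs $\{\gamma_i(y,t)y\}$, with $\gamma_i-1$ small in $C^{1,1/4}$. We pull the solutions back to $D$ by $\Phi_i:=\Phi_{\gamma_i-1}$, with Jacobian $J_i$. The material derivative becomes
\[
D_i=\pa_t+\BB_i\cdot\nabla,\qquad\BB_i:=(\nabla\Phi_i)^{-1}(\Bu_i-\pa_t\Phi_i).
\]
The kinematic condition is $\pa_t\gamma_i=\Bu_i\cdot\BN_i$, where $\BN_i:=y-\nabla_\Sigma\gamma_i/\gamma_i$. By Definition \ref{def:sol}, the quantities $\|\Bu_i\|_\infty$, $\|\pa_t\Phi_i\|_\infty$ and $\|\nabla\rho_i\|_6$ are bounded, and
\[
\Theta:=1+\sum_{i=1,2}\big(\|\gamma_i\|_{C^2}+\|\pa_t\gamma_i\|_{C^1}+\|\nabla\Bu_i\|_\infty+\|D_i\Bu_i\|_6\big)
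\]
is square integrable in time. A bar denotes the difference of a quantity for the two solutions, for instance $\bar\Bu=\Bu_1-\Bu_2$. Set
\[
e:=\|\bar\Bu\|_2+\|\bar\rho\|_2+\|\bar\gamma\|_{H^1_2(\Sigma)},\qquad d:=e+\|\nabla\bar\Bu\|_2 .
\]
The kinematic condition and the mapping properties of $h\mapsto\Phi_h$ give
\begin{equation}\label{es:diff}
\|\nabla\bar\Phi\|_{L_2\cap L_3}\le Ce,\qquad\|\pa_t\bar\gamma\|_2+\|\bar\BB\|_{L_2\cap L_3}\le Cd .
\end{equation}
The continuity equations yield
\[
\|D_1\bar\rho\|_2\le\|\bar\BB\|_3\|\nabla\rho_2\|_6+C(d+\Theta e)\le C\Theta d .
\]

Next subtract the two weak forms \eqref{eq:weak} and test with $\bar\Bu$. The difference of the inertial terms is
\[
\rho_1J_1D_1\bar\Bu+\rho_1J_1\bar\BB\cdot\nabla\Bu_2+\overline{\rho J}\,D_2\Bu_2 .
\]
After testing, the last two terms contribute at most
\[
C\|\bar\BB\|_2\|\nabla\Bu_2\|_\infty\|\bar\Bu\|_2+\|\overline{\rho J}\|_2\|D_2\Bu_2\|_6\|\bar\Bu\|_3\le C\Theta ed .
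\]
By \eqref{es:coercive} and \eqref{es:diff}, the viscous and pressure terms contribute at least $c\|\nabla\bar\Bu\|_2^2-C\Theta ed$.

The surface term, moved to the left-hand side, is $\int_\Sigma(\bar{\mathcal H}\,\BN_1+\mathcal H_2\bar\BN)\cdot\bar\Bu$. Here
\[
\mathcal H:=\gamma^{N-1}(H+\varpi)=-\di_\Sigma F_p(\gamma,\nabla_\Sigma\gamma)+F_\gamma(\gamma,\nabla_\Sigma\gamma),\qquad F(\gamma,p):=\gamma^{N-2}\sqrt{\gamma^2+|p|^2}+\frac{\varpi\gamma^N}N .
\]
The part containing $\mathcal H_2$ is $O(\Theta ed)$. Since $F$ is strictly convex in $p$,
\[
\bar{\mathcal H}=-\di_\Sigma(\BBB\nabla_\Sigma\bar\gamma)+O\big(\Theta(|\bar\gamma|+|\nabla_\Sigma\bar\gamma|)\big),
\]
where $\BBB$ is symmetric, bounded and uniformly positive, and $|\pa_t\BBB|+|\nabla_\Sigma\BBB|\le C\Theta$. The remainder again contributes $O(\Theta ed)$. In the main part we insert
\[
\BN_1\cdot\bar\Bu=\pa_t\bar\gamma+\frac{\Bu_2}{\gamma_1}\cdot\nabla_\Sigma\bar\gamma-\frac{\Bu_2\cdot\nabla_\Sigma\gamma_2}{\gamma_1\gamma_2}\,\bar\gamma .
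\]
The coefficients in this formula have $C^1$ norms at most $C\Theta$. Integration by parts gives
\[
-\int_\Sigma\di_\Sigma(\BBB\nabla_\Sigma\bar\gamma)\,\BN_1\cdot\bar\Bu=\frac12\frac d{dt}\int_\Sigma\BBB\nabla_\Sigma\bar\gamma\cdot\nabla_\Sigma\bar\gamma+O(\Theta e^2).
\]
Collecting these estimates, we arrive at
\[
\frac d{dt}\Big(\int_D\rho_1J_1(|\bar\Bu|^2+\bar\rho^2)+\int_\Sigma\big(\BBB\nabla_\Sigma\bar\gamma\cdot\nabla_\Sigma\bar\gamma+\bar\gamma^2\big)\Big)+c\|\nabla\bar\Bu\|_2^2\le C\Theta ed\le c\|\nabla\bar\Bu\|_2^2+C\Theta^2e^2 .
\]
The differentiated quantity is comparable to $e^2$, and $e(t_0)=0$. By Gronwall's lemma, $e=0$.\qed

\begin{thebibliography}{99}
\bibitem{ADN} S. Agmon, A. Douglis, L. Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II, \emph{Comm. Pure Appl. Math.} 17 (1964).
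\bibitem{CCFGG} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo, J. G\'omez-Serrano, Splash singularities for the free boundary Navier--Stokes equations, \emph{Ann. PDE} 5 (2019).
\bibitem{CS} D. Coutand, S. Shkoller, On the splash singularity for the free-surface of a Navier--Stokes fluid, \emph{Ann. Inst. H. Poincar\'e C} 36 (2019).
\bibitem{Cr} D. G. Crowdy, An elliptical-pore model for late-stage planar viscous sintering, \emph{J. Fluid Mech.} 501 (2004).
\bibitem{EvBS} Y. Enomoto, L. von Below, Y. Shibata, On some free boundary problem for a compressible barotropic viscous fluid flow, \emph{Ann. Univ. Ferrara} 60 (2014).
\bibitem{GH} M. Gage, R. S. Hamilton, The heat equation shrinking convex plane curves, \emph{J. Differential Geom.} 23 (1986).
\bibitem{GG} Y. Giga, Z. Gu, On existence of a collapsed bubble with surface tension in viscous incompressible fluid, arXiv:2606.31266.
\bibitem{GP} M. G\"unther, G. Prokert, Existence results for the quasistationary motion of a free capillary liquid drop, \emph{Z. Anal. Anwendungen} 16 (1997).
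\bibitem{Ho} D. Hoff, Global solutions of the Navier--Stokes equations for multidimensional compressible flow with discontinuous initial data, \emph{J. Differential Equations} 120 (1995).
\bibitem{Hop} R. W. Hopper, Plane Stokes flow driven by capillarity on a free surface. Part 2, \emph{J. Fluid Mech.} 230 (1991).
\bibitem{Hu} G. Huisken, Flow by mean curvature of convex surfaces into spheres, \emph{J. Differential Geom.} 20 (1984).
\bibitem{JT} H. K. Jenssen, C. Tsikkou, Non-isentropic cavity flow for the multi-d compressible Euler system, arXiv:2509.16435.
\bibitem{KW} S. Kanchika, F. Wakai, Surface tension-pressure superposition principle for anisotropic shrinkage of an ellipsoidal pore in viscous sintering, \emph{J. Eur. Ceram. Soc.} 38 (2018).
\bibitem{LM} J.-L. Lions, E. Magenes, \emph{Non-homogeneous boundary value problems and applications I}, Springer, 1972.
\bibitem{LY} T. Luo, S. Yang, Cavity collapse and kinetic energy concentration in three-dimensional free-boundary Euler flow, arXiv:2610.23605.
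\bibitem{MS} J. K. Mackenzie, R. Shuttleworth, A phenomenological theory of sintering, \emph{Proc. Phys. Soc. B} 62 (1949).
\bibitem{Mo} C. B. Morrey, \emph{Multiple integrals in the calculus of variations}, Springer, 1966.
\bibitem{PM} M. S. Plesset, T. P. Mitchell, On the stability of the spherical shape of a vapor cavity in a liquid, \emph{Quart. Appl. Math.} 13 (1956).
\bibitem{Po} H. Poritsky, The collapse or growth of a spherical bubble or cavity in a viscous fluid, \emph{Proc. First U.S. Nat. Congr. Appl. Mech.}, 1952.
\bibitem{PS} J. Pr\"uss, G. Simonett, \emph{Moving interfaces and quasilinear parabolic evolution equations}, Birkh\"auser, 2016.
\bibitem{Ra} Lord Rayleigh, On the pressure developed in a liquid during the collapse of a spherical cavity, \emph{Phil. Mag.} 34 (1917).
\bibitem{SZ} Y. Shibata, X. Zhang, Global wellposedness of the 3D compressible Navier--Stokes equations with free surface in the maximal regularity class, \emph{Nonlinearity} 36 (2023).
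\bibitem{ST} V. A. Solonnikov, A. Tani, Evolution free boundary problem for equations of motion of viscous compressible barotropic liquid, Lecture Notes in Math. 1530, Springer, 1992.
\bibitem{Za} E. I. Zababakhin, The collapse of bubbles in a viscous liquid, \emph{J. Appl. Math. Mech.} 24 (1960).
\bibitem{Zj} W. M. Zaj\c{a}czkowski, On nonstationary motion of a compressible barotropic viscous capillary fluid bounded by a free surface, \emph{SIAM J. Math. Anal.} 25 (1994).
\bibitem{Zh} X. Zhang, The $\mathcal R$-bounded operator families arising from the study of the barotropic compressible flows with free surface, arXiv preprint, October 2019.
\bibitem{ZZ} L. Zhao, L. Zou, The viscous damping of three dimensional spherical gas bubble inside unbounded compressible liquid, arXiv:2212.00299.
\end{thebibliography}
\end{document}
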